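\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\wh}{\widehat}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CE}{\mathcal{E}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetric fifth and sixth power $L$-functions]{On residual representations of exceptional groups and the symmetric fifth and sixth power $L$-functions for $\GL_2$}
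\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over a number field, not of dihedral, tetrahedral or octahedral type. We prove that the completed symmetric fifth and sixth power $L$-functions of $\pi$, twisted by any Hecke character, are entire and bounded in vertical strips. For Maass forms this was known only up to the fourth power. We induce residual representations of $E_7$ to $E_8$, and show that a pole would produce a square-integrable automorphic form with a non-unitary local component. As an application, we obtain square-root cancellation in smooth sums of Hecke eigenvalues over fifth and sixth powers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Let $k$ be a number field with ring of adeles $\A$, and let $\pi=\otimes_v\pi_v$ be an irreducible unitary cuspidal automorphic representation of $\GL_2(\A)$ with central character $\omega$. The Ramanujan conjecture predicts that every $\pi_v$ is tempered. Hazeltine, Jiang, Liu, Lo and Zhang (\cite{HJLLZ25}) determined which complementary Arthur representations of split $p$-adic symplectic and odd orthogonal groups are unitary; see also \cite{AM25}. From this they derived restrictions on the local components of self-dual cuspidal representations of $\GL_N$. Their argument places the cuspidal representation in an Arthur parameter of a larger group and uses the unitarity of the discrete spectrum of that group. For $\GL_2$, it gives temperedness at the finite places when $\pi$ is of orthogonal type.

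For general $\pi$, the route to the Ramanujan conjecture proposed by Langlands goes through the symmetric power $L$-functions. Let $\phi_v$ be the $L$-parameter of $\pi_v$. For $m\geq 0$ and a unitary Hecke character $\chi$, put
\[
\Lambda(s,\pi,\Sym^m\otimes\chi):=\prod_v L(s,\Sym^m\phi_v\otimes\chi_v),
\]
where $v$ runs over all places of $k$.

\begin{conj}[{Langlands, \cite{Lan70}}]\label{conj sym}
For every $m\geq 1$, the function $\Lambda(s,\pi,\Sym^m\otimes\chi)$ has a meromorphic continuation and a functional equation, and it has no poles off the lines $\re s=0$ and $\re s=1$.
\end{conj}

For $m=2$ the conjecture is due to Shimura and Gelbart--Jacquet (\cite{Shi75,GJ78}), for $m=3$ to Kim--Shahidi (\cite{KS99,KS02a}), and for $m=4$ to Kim (\cite{Kim03}). Newton and Thorne proved it for all $m$ when $\pi$ comes from a Hilbert modular form of regular weight (\cite{NT22}). Their method needs Galois representations and does not apply to Maass forms. For general $\pi$ and $5\leq m\leq 9$, Kim and Shahidi obtained the meromorphic continuation and the functional equation (\cite{KS02b}). To our knowledge, holomorphy in the critical strip has been open for every $m\geq5$. We settle the next two cases.

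\begin{thm}\label{thm main}
Suppose that $\pi$ is not of dihedral, tetrahedral or octahedral type. Let $m\in\{5,6\}$, and let $\chi$ be any unitary Hecke character. Then $\Lambda(s,\pi,\Sym^m\otimes\chi)$ is entire and bounded in vertical strips, and
\[
\Lambda(s,\pi,\Sym^m\otimes\chi)=\varepsilon(s,\pi,\Sym^m\otimes\chi)\,\Lambda(1-s,\pi^\vee,\Sym^m\otimes\chi^{-1}).
\]
\end{thm}

There is no hypothesis on the field, the ramification or the Archimedean components. In the excluded cases $\pi$ comes from a representation of the Weil group with solvable image, and the $L$-functions factor into automorphic ones. Thus Conjecture \ref{conj sym} holds for all $\pi$ and all $m\leq6$.

The difficulty is that these $L$-functions have been accessible only as quotients. For instance,
\[
\Lambda(s,\pi,\Sym^5)=\frac{\Lambda(s,\Sym^4\pi\times\pi)}{\Lambda(s,\Sym^3\pi\otimes\omega)},
\]
and one has to show that the numerator vanishes at every zero of the denominator. We separate the factors by means of an Arthur $\SL_2$. There are two residual representations of $E_7$ built from $\pi$. Up to twists by characters, their Arthur parameters act on the $56$-dimensional representation as
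\begin{equation}\label{eq parameters}
\begin{gathered}
(\Sym^5\pi\boxtimes S_3)\oplus(\Sym^3\pi\boxtimes S_7)\oplus(\pi\boxtimes S_5),\\
(\Sym^6\pi\boxtimes S_4)\oplus(\Sym^4\pi\boxtimes S_2)\oplus(\Sym^2\pi\boxtimes S_6),
\end{gathered}
\end{equation}
where $S_b$ is the irreducible representation of $\SL_2(\BC)$ of dimension $b$. We induce them to $E_8$. The three integers $b$ in each line are distinct, so the three $L$-functions enter the constant term with different shifts, and their critical strips do not overlap. The parameters \eqref{eq parameters} only motivate the construction. No case of Arthur's conjectures is used.

The proof of Theorem \ref{thm main} has two steps.
\begin{enumerate}
\item[(i)] A pole of $\Lambda(s,\pi,\Sym^m\otimes\chi)$ with $\frac12\leq\re s<1$ produces a non-zero square-integrable automorphic form on $E_8$ with explicit Satake parameters.
\item[(ii)] At a suitable finite place, the spherical representation with that Satake parameter is not unitary.
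\end{enumerate}
The idea of excluding poles through the unitarity of the residual spectrum is due to Kim and Kim--Shahidi (\cite{Kim99,KS99}), who applied it to cuspidal data on a maximal Levi subgroup. The new point is Step (i). The pole lies outside the positive Weyl chamber of the cuspidal data, where the zeros of $L$-functions do cause poles of the cuspidal Eisenstein series. We observe that, after the residue along $E_7$ has been taken, such poles can occur only in those summands of the constant term whose exponents are square-integrable. Holomorphy of other quotients of $L$-functions has been studied by a different method, based on the trace formula, in \cite{JZ87,Yan21}.

We give two applications. The first concerns twists of higher degree.

\begin{cor}\label{cor twists}
Let $\pi$ and $m$ be as in Theorem \ref{thm main}. Let $K/k$ be a tower of cyclic extensions, let $\eta$ be a unitary Hecke character of $K$, and let $\rho=\Ind_{W_K}^{W_k}\eta$. Then $\prod_vL(s,\Sym^m\phi_v\otimes\rho_v)$ is entire. In particular, this holds for every Artin representation $\rho$ with nilpotent image.
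\end{cor}

\begin{cor}\label{cor sums}
Let $a(n)$ be the normalized Hecke eigenvalues of a Hecke--Maass cusp form for $\SL_2(\Z)$. For $m\in\{5,6\}$, $h\in C_c^\infty(0,\infty)$ and $\epsilon>0$, we have
\[
\sum_{n\geq1}a(n^m)\,h(n/X)\ll X^{\frac12+\epsilon}\qquad(X\geq1),
\]
where the implied constant depends on the form, $h$ and $\epsilon$.
\end{cor}

\begin{remark}
We do not prove that $\Sym^5\pi$ or $\Sym^6\pi$ is automorphic, and we do not improve the exponent $\frac7{64}$ towards the Ramanujan conjecture. The known converse theorems would require twists by cuspidal representations of higher rank, whereas the Levi subgroup of type $E_7$ in $E_8$ leaves room only for $\GL_1$.
\end{remark}

The paper is organized as follows. In \S\ref{sec pre} we collect the facts on symmetric powers and Eisenstein series that we use. In \S\ref{sec nonunitary} we prove a criterion for non-unitarity and find the place at which it will be applied. The cuspidal data on $E_8$ are constructed in \S\ref{sec data}, and their intertwining operators are studied in \S\ref{sec operators}. Theorem \ref{thm main} is proved in \S\ref{sec proof}, and the two corollaries in \S\ref{sec applications}.

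\section{Notation and Preliminaries}\label{sec pre}

We write $\Lambda$ for completed $L$-functions, and $L^S$ for Euler products over the places outside a finite set $S$. For a finite place $v$, let $q_v$ be the cardinality of the residue field and $\varpi_v$ a uniformizer. From now on, $\pi$ is not of dihedral, tetrahedral or octahedral type.

\subsection{Symmetric power \texorpdfstring{$L$}{L}-functions}

We use the following known results.

\begin{enumerate}
\item[(S1)] For $l\leq4$, there is a unitary cuspidal representation $\Sym^l\pi$ of $\GL_{l+1}(\A)$ with $L$-parameter $\Sym^l\phi_v$ at every place $v$. The lifts are constructed in \cite{GJ78,KS02a,Kim03}, see also \cite{Hen09}, and their cuspidality is proved in \cite{KS02b}.
\item[(S2)] If $\pi_v$ is not tempered, then it is the principal series $\mu\lvert\cdot\rvert_v^{x}\times\mu\lvert\cdot\rvert_v^{-x}$, with $\mu$ unitary and $0<x\leq\frac7{64}$ (\cite[Appendix 2]{Kim03}, \cite{BB11}).
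\item[(S3)] Let $\tau_1,\tau_2$ be unitary cuspidal representations of general linear groups. Then $\Lambda(s,\tau_1\times\tau_2)$ has the usual functional equation and is non-zero for $\re s\geq1$. It is holomorphic except for simple poles at $s=it$ and $s=1+it$ when $\tau_1\otimes\lvert\det\rvert^{it}\cong\tau_2^\vee$. If there is no such $t$, it is entire of order one. Its local factors are those of the tensor product of the $L$-parameters. See \cite{JS81,JPSS83,Sha81,MW89,GS01,HT01,Hen00}.
\end{enumerate}

For $5\leq l\leq 8$, the Clebsch--Gordan formula gives
\begin{equation}\label{eq quotient}
\Lambda(s,\pi,\Sym^l\otimes\chi)=\frac{\Lambda(s,\Sym^4\pi\times(\Sym^{l-4}\pi\otimes\chi))}{\Lambda(s,\Sym^3\pi\times(\Sym^{l-5}\pi\otimes\omega\chi))}.
\end{equation}
Write $A^j$ for the representation $\Sym^{2j}\otimes\det^{-j}$ of $\GL_2(\BC)$.

\begin{lemma}[{cf.\ \cite{KS02b}}]\label{lem sym}
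Let $0\leq l\leq8$, and let $\chi$ be unitary.
\begin{enumerate}
\item The function $\Lambda(s,\pi,\Sym^l\otimes\chi)$ is meromorphic, satisfies the functional equation, and is holomorphic and non-zero for $\re s>1$.
\item If $1\leq l\leq7$, it is also holomorphic and non-zero on $\re s=1$.
\item For $1\leq j\leq4$, the function $\Lambda(s,\pi,A^j)$ is holomorphic and non-zero at $s=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (S1), (S3) and \eqref{eq quotient}. For $5\leq l\leq7$, each Rankin--Selberg function in \eqref{eq quotient} pairs cuspidal representations of different ranks, so it is entire. For $l=8$ and $\chi=\omega^{-4}$, the numerator and the denominator both have a simple pole at $s=1$.
\end{proof}

\subsection{Eisenstein series}\label{sec Eis}

Let $G$ be the split group of type $E_8$ over $k$, with a Borel subgroup, a split maximal torus $T$, and Weyl group $W$. Let $\wh T\subset\wh G$ be the dual groups. We denote by $R$ the set of roots of $\wh G$, which are the coroots of $G$. Both $G$ and $\wh G$ are adjoint and simply connected.

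Let $P=MN$ be a standard parabolic subgroup, and put
\[
\fa_M^*:=X^*(M)\otimes\R=X_*(Z(\wh M))\otimes\R .
\]
We give this space the $W$-invariant inner product $(\ ,\ )$. The roots in $R$ restrict to linear forms on $\fa_M^*$. Let $\Sigma$ be the set of non-zero restrictions of positive roots. For $\gamma\in\Sigma$, let $r_\gamma$ be the representation of $\wh M$ on the sum of the root spaces whose roots restrict to $\gamma$.

Let $W(M)$ be the set of $w\in W$ which have minimal length in $wW_M$ and for which $wMw^{-1}$ is a standard Levi subgroup. For $w\in W(M)$, let $\Sigma(w)\subseteq\Sigma$ consist of those $\gamma$ whose roots are made negative by $w$. The map sending $w$ to
\[
C_w:=\{\mu\in\fa_M^*\mid \gamma(\mu)<0\text{ for }\gamma\in\Sigma(w),\ \gamma(\mu)>0\text{ for }\gamma\in\Sigma\setminus\Sigma(w)\}
\]
is a bijection from $W(M)$ onto the set of chambers of $\fa_M^*$. The chamber $C_w$ is the one that $w$ carries to the positive chamber of $wMw^{-1}$.

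Let $\sigma$ be a unitary cuspidal representation of $M(\A)$. For $\lambda\in\fa_M^*\otimes\BC$, let $I(\sigma,\lambda)$ be the normalized induced representation. We take sections $f$ which are finite under a maximal compact subgroup and whose restriction to it is independent of $\lambda$. Let $E(f,\lambda)$ be the Eisenstein series, and let $M(w,\lambda)=\otimes_vA_v(w,\lambda)$ be the standard intertwining operators. We need the following parts of the theory of Langlands.

\begin{enumerate}
\item[(E1)] (\cite[II.1.7, IV.1]{MW95}) The families $E(f,\lambda)$ and $M(w,\lambda)f$ are meromorphic. The operator $M(w,\lambda)$ is a product of rank one operators, and its singularities lie on hyperplanes $\gamma(\lambda)=\mathrm{const}$ with $\gamma\in\Sigma(w)$. The cuspidal component of the constant term of $E(f,\lambda)$ along a standard parabolic subgroup with Levi subgroup $M'$ is
\[
\sum_{w\in W(M),\ wMw^{-1}=M'}M(w,\lambda)f .
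\]
The summand indexed by $w$ has exponent $w\lambda$.
\item[(E2)] (\cite[I.4.10, IV.1.9]{MW95}) A meromorphic family of automorphic forms obtained from $E(f,\lambda)$ by multiplication by polynomials and restriction to hyperplanes is holomorphic wherever the cuspidal components of all its constant terms are holomorphic. Its values there are automorphic forms.
\item[(E3)] (\cite[I.4.11]{MW95}) An automorphic form is square-integrable if the real parts of all its cuspidal exponents are strictly negative combinations of the simple roots. For the exponent $w\lambda$, this condition says that
\[
(\re\lambda,\mu)<0\quad\text{for all non-zero }\mu\in\overline{C_w}.
\]
\item[(E4)] (\cite{Lan71}) At a finite place where $\sigma$ is unramified, $A_v(w,\lambda)$ sends the normalized spherical vector to the normalized spherical vector multiplied by
\begin{equation}\label{eq cv}
c_v(w,\lambda):=\prod_{\gamma\in\Sigma(w)}\frac{L(\gamma(\lambda),\sigma_v,r_\gamma)}{L(1+\gamma(\lambda),\sigma_v,r_\gamma)}.
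\end{equation}
\end{enumerate}
In (E4) we ignore the constants that come from the choice of Haar measures.

\section{A criterion for non-unitarity}\label{sec nonunitary}

\subsection{Spherical unitary representations}

Fix a finite place $v$, and put $q=q_v$. Every $g\in\wh T$ can be written as $g=cq^{-\nu}$, with $c$ in the maximal compact subgroup of $\wh T$ and $\nu\in X_*(\wh T)\otimes\R$. Let $J(g)$ be the irreducible spherical representation of $G(k_v)$ with Satake parameter $g$. Put
\[
R_c:=\{\delta\in R\mid\delta(c)=1\}.
\]
A \emph{segment} is a set $\{x,x-1,\dots,x-j\}$ of real numbers, and its \emph{center} is $x-\frac j2$.

\begin{thm}[Barbasch--Moy, Barbasch, Tadi\'c]\label{thm spherical}
Suppose that $J(cq^{-\nu})$ is unitary, and let $R'$ be an irreducible component of $R_c$. Write the projection of $\nu$ to this component in the standard coordinates $(\nu_1,\dots,\nu_n)$.
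\begin{enumerate}
\item If $R'$ is of type $A_{n-1}$ and $\sum_i\nu_i=0$, then the multi-set $\{\nu_1,\dots,\nu_n\}$ is a disjoint union of segments with centers in $(-1,1)$.
\item If $R'$ is of type $D_n$, then the same holds for the multi-set $\{\pm\nu_1,\dots,\pm\nu_n\}$.
\end{enumerate}
\end{thm}

Indeed, $G$ is adjoint, so the reduction to real infinitesimal character in \cite{BM89,BM93} applies. It shows that the spherical representation with real parameter $(\nu_1,\dots,\nu_n)$, of the split group whose dual root system is $R'$, is unitary. The two assertions are then weak forms of the classification of spherical unitary representations. For type $A$ this is in \cite{Tad86}, and for type $D$ it is in \cite{BM96,Bar10}; see also \cite{MT11}.

\subsection{The criterion}

Let $\theta$ be the highest root of $R$. The \emph{level} of $\delta\in R$ is $\langle\delta,\theta^\vee\rangle$. In the numbering of Bourbaki, it is the coefficient of $\alpha_8$ in $\delta$. The only root of level two is $\theta$.

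\begin{prop}\label{prop criterion}
Suppose that the following conditions hold.
\begin{enumerate}
\item[(a)] $\theta(c)=1$ and $\theta(\nu)\geq3$.
\item[(b)] $R_c$ contains fewer than $20$ roots of level one.
\item[(c)] $\delta(\nu)\notin\Z$ for every root $\delta$ of level one.
\end{enumerate}
Then $J(cq^{-\nu})$ is not unitary.
\end{prop}

\begin{proof}
Suppose that it is unitary. Let $R'$ be the component of $R_c$ containing $\theta$, and let $h$ be its Coxeter number. The root system $R'$ is simply laced, so it has exactly $2h-4$ roots of level one. For the types $E_6,E_7,E_8$ this number is at least $20$. Hence $R'$ is of type $A$ or $D$ by (b), and Theorem \ref{thm spherical} applies.

In type $A_{n-1}$, choose coordinates with $\theta=e_1-e_n$. The roots of level one are $e_1-e_i$ and $e_i-e_n$ for $1<i<n$. By (c), neither $\nu_1$ nor $\nu_n$ lies in a segment with such a $\nu_i$. They do not form a segment together, because $\nu_1-\nu_n\geq3$. So $\{\nu_1\}$ and $\{\nu_n\}$ are segments of the decomposition. Their centers cannot both lie in $(-1,1)$.

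In type $D_n$, choose coordinates with $\theta=e_1+e_2$ and $\nu_1\geq\nu_2$. The roots of level one are $e_1\pm e_i$ and $e_2\pm e_i$ for $i\geq3$. By (c), the segment containing the entry $\nu_1$ consists of entries among $\pm\nu_1,\pm\nu_2$. If it contains neither $-\nu_1$ nor $-\nu_2$, then its center is $\nu_1$ or $\frac{\nu_1+\nu_2}2$, which is at least $\frac32$. Otherwise its diameter is at least $\nu_1+\nu_2\geq3$, so it consists of all four entries. These must then be $\pm\frac32,\pm\frac12$, which contradicts $\nu_1+\nu_2\geq3$.
\end{proof}

\subsection{The choice of a place}

If $\pi_v$ is unramified, let $z_v$ be the ratio of its two Satake parameters, which is defined up to inversion. Since $\pi_v$ is unitary, either $|z_v|=1$ or $z_v$ is real and positive.

\begin{lemma}\label{lem place}
There are infinitely many finite places $v$ such that $\pi_v$ is unramified, $|z_v|=1$, and $z_v^j\neq1$ for $1\leq j\leq4$.
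\end{lemma}

\begin{proof}
Suppose not, and let $S$ be a finite set containing these places and all Archimedean and ramified places. Put $t=z+z^{-1}$ and
\[
p(z):=(4-t^2)\,t\,(t+1).
\]
Expanding, we find that $p(z)$ is the trace of $\diag(z,1)$ on the virtual representation $1+A^1+A^2-A^4$. The function $p$ vanishes at the roots of unity of order at most four, and $p(z)\leq0$ for $z>0$. Hence $p(z_v^n)\leq0$ for all $v\notin S$ and all $n\geq1$. Consider
\[
F(s):=\frac{\zeta_k^S(s)L^S(s,\pi,A^1)L^S(s,\pi,A^2)}{L^S(s,\pi,A^4)}=\exp\sum_{v\notin S}\sum_{n\geq1}\frac{p(z_v^n)}{nq_v^{ns}}.
\]
By Lemma \ref{lem sym} and (S2), $F$ is holomorphic and non-zero for $\re s>1$, and it has a pole at $s=1$. The coefficients of the last series have constant sign, so it converges for $s>1$ by Landau's lemma. Thus $0<F(s)\leq1$ for $s>1$, a contradiction.
\end{proof}

\section{Cuspidal data on two Levi subgroups of \texorpdfstring{$E_8$}{E8}}\label{sec data}

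\subsection{The gradings}

We number the simple roots as in Bourbaki. Thus $\alpha_1,\alpha_3,\alpha_4,\dots,\alpha_8$ form a chain, and $\alpha_2$ is joined to $\alpha_4$. Fix $m\in\{5,6\}$. Put $\beta:=\alpha_8$, and define $\alpha$ and the integers $d,e$ by the following table.
\[
\begin{array}{c|c|c|c|c}
m&\alpha&d&e&\wh M_{\der}\\\hline
5&\alpha_4&6&2&\SL_4\times\SL_3\times\SL_2\\
6&\alpha_5&5&1&\SL_5\times\SL_3
\end{array}
\]
Here $M$ is the standard Levi subgroup obtained by deleting the nodes $\alpha$ and $\beta$. Deleting only $\beta$ gives the Levi subgroup of type $E_7$. We also write $\alpha,\beta,\theta$ for the restrictions of these roots to the plane $\fa_M^*$. Then $\theta=2\beta+d\alpha$. The set $\Sigma$ consists of $\theta$, some positive multiples of $\alpha$, and the forms
\[
\gamma_j:=\beta+j\alpha\qquad(0\leq j\leq d).
\]
The $\gamma_j$ account for the $56$ roots of level one.

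Let $\Phi_0:\SL_2(\BC)\to\wh M$ be a principal homomorphism taking the diagonal torus into $\wh T$. On each factor $\SL_n$ it is $\Sym^{n-1}$. Write $[l]$ for the representation $\Sym^l$ of $\SL_2(\BC)$, and $V_n$ for the standard representation of $\SL_n$ or its dual. The representations $r_\gamma$ are as follows. For $m=5$,
\begin{equation}\label{table5}
\begin{array}{c|c|l}
\gamma&r_\gamma&r_\gamma\circ\Phi_0\\\hline
\alpha&V_4\otimes V_3\otimes V_2&[6]+2[4]+2[2]+[0]\\
2\alpha&\wedge^2V_4\otimes V_3&[6]+[4]+2[2]\\
3\alpha&V_4\otimes V_2&[4]+[2]\\
4\alpha&V_3&[2]\\
\gamma_0,\gamma_6&V_4&[3]\\
\gamma_1,\gamma_5&V_3\otimes V_2&[3]+[1]\\
\gamma_2,\gamma_4&V_4\otimes V_3&[5]+[3]+[1]\\
\gamma_3&\wedge^2V_4\otimes V_2&[5]+[3]+[1]\\
\theta&1&[0]
\end{array}
\end{equation}
and for $m=6$,
\begin{equation}\label{table6}
\begin{array}{c|c|l}
\gamma&r_\gamma&r_\gamma\circ\Phi_0\\\hline
\alpha&\wedge^2V_5\otimes V_3&[8]+[6]+2[4]+[2]+[0]\\
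2\alpha&V_5\otimes V_3&[6]+[4]+[2]\\
3\alpha&V_5&[4]\\
\gamma_0,\gamma_5&V_3&[2]\\
\gamma_1,\gamma_4&\wedge^2V_5&[6]+[2]\\
\gamma_2,\gamma_3&V_5\otimes V_3&[6]+[4]+[2]\\
\theta&1&[0]
\end{array}
\end{equation}
The middle columns are read off from the list of roots of $E_8$, by pairing the lowest root above each $\gamma$ with the simple coroots of $\wh M$. The last columns follow from the Clebsch--Gordan formula. The dimensions add up to $110$ and $107$, the numbers of positive roots outside $\wh M$.

Two features of the tables drive the proof. The representation $r_\alpha\circ\Phi_0$ contains $[0]$ exactly once, and
\begin{equation}\label{eq key}
r_{\gamma_e}\circ\Phi_0\cong(r_{\gamma_{e-1}}\circ\Phi_0)\oplus[m].
\end{equation}

\subsection{The cuspidal representation}\label{sec sigma}

Since $\wh G$ is adjoint, the map $(\alpha,\beta):Z(\wh M)\to(\BC^\times)^2$ is an isomorphism. In particular, $\theta^\vee$ is the cocharacter of $Z(\wh M)$ on which $\alpha$ is $0$ and $\beta$ is $1$. The tables show that the central element $\Phi_0(-1)$ equals $\theta^\vee((-1)^m)$. We can therefore define $\Phi:\GL_2(\BC)\times\BC^\times\to\wh M$ by
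\[
\Phi(ag,x):=\Phi_0(g)\,\theta^\vee(a^mx)\qquad(g\in\SL_2(\BC),\ a,x\in\BC^\times).
\]
If $\gamma$ has level $i$, then a summand $[l]$ of $r_\gamma\circ\Phi_0$ becomes the summand $\Sym^l\otimes\det^{(im-l)/2}\otimes x^i$ of $r_\gamma\circ\Phi$.

Let $\chi$ be a unitary Hecke character. We construct a cuspidal representation of $M(\A)$ with local parameters $\Phi\circ(\phi_v,\chi_v)$. We have $M_{\der}=\prod_i\SL_{n_i}$ with $n_i\leq5$. The standard representations of the factors extend to $M$, which gives a homomorphism
\[
\iota:M\to\prod_i\GL_{n_i}
\]
that is the identity on derived groups. The center of $M$ is a split torus. By Hilbert's Theorem 90, $M$ surjects onto its adjoint group on local and on adelic points. So the pull-back by $\iota$ of an irreducible cuspidal representation is irreducible and cuspidal.

Let $\wh\iota:\prod_i\GL_{n_i}(\BC)\to\wh M$ be the dual map. The homomorphisms $\Phi$ and $\wh\iota\circ(\Sym^{n_i-1})_i$ agree on $\SL_2(\BC)$. Hence they differ by $\zeta_1(\det)\zeta_2(x)$, for some $\zeta_1,\zeta_2\in X_*(Z(\wh M))=X^*(M)$. Using (S1), we put
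\[
\sigma:=\Big(\bigotimes_i\Sym^{n_i-1}\pi\Big)\circ\iota\ \otimes(\omega\circ\zeta_1)(\chi\circ\zeta_2).
\]
This is a unitary cuspidal representation of $M(\A)$, and it has the following local properties.
\begin{itemize}
\item If $\pi_v$ is tempered, then $\sigma_v$ is tempered.
\item If $\pi_v$ is not tempered, then $\sigma_v$ is the full principal series with parameter $\Phi\circ(\phi_v,\chi_v)$. Indeed, each $\Sym^{n_i-1}\pi_v$ is an irreducible principal series by (S2).
\item If $v$ is finite and $\pi_v,\chi_v$ are unramified, then $\sigma_v$ is unramified, with Satake parameter $\Phi(c(\pi_v),\chi_v(\varpi_v))$. Here $c(\pi_v)$ is the Satake parameter of $\pi_v$.
\end{itemize}

At every place we \emph{define} $L(s,\sigma_v,r_\gamma):=L(s,r_\gamma\circ\Phi\circ(\phi_v,\chi_v))$, and we let $\Lambda(s,r_\gamma)$ be the product over all places. Each $\Lambda(s,r_\gamma)$ is a product of functions covered by Lemma \ref{lem sym}.

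\begin{lemma}\label{lem L}\
\begin{enumerate}
\item Every $\Lambda(s,r_\gamma)$ is holomorphic and non-zero for $\re s>1$.
\item $\Lambda(s,r_\alpha)$ has a simple pole at $s=1$.
\item $\Lambda(s,r_{\gamma_{e-1}})$ is holomorphic and non-zero for $\re s<0$.
\item $\Lambda(s,r_{\gamma_e})=\Lambda(s,r_{\gamma_{e-1}})\,\Lambda(s,\pi,\Sym^m\otimes\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{lem sym}(1), and Part (3) follows from it by the functional equation. The representation $r_\alpha\circ\Phi$ is the sum of one trivial representation and some $A^j$ with $1\leq j\leq4$. So Part (2) follows from Lemma \ref{lem sym}(3). Part (4) is \eqref{eq key}.
\end{proof}

\subsection{The chambers}

For $u\in\BC$, define $\lambda(u)\in\fa_M^*\otimes\BC$ by $\alpha(\lambda(u))=1$ and $\gamma_e(\lambda(u))=u$. Since $d-2e=m-3$, we have
\begin{equation}\label{eq values}
\gamma_j(\lambda(u))=u+j-e,\qquad\theta(\lambda(u))=2u+m-3.
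\end{equation}
For the rest of the paper, $u_0$ is a real number with $\frac12\leq u_0<1$, and $\lambda_0:=\lambda(u_0)$. By \eqref{eq values}, no element of $\Sigma$ vanishes at $\lambda_0$.

We divide $W(M)$ into three subsets:
\begin{align*}
W_0&:=\{w\mid\alpha\notin\Sigma(w)\},\\
W_1&:=\{w\mid\alpha\in\Sigma(w),\ \gamma_e\notin\Sigma(w)\},\\
W_2&:=\{w\mid\alpha\in\Sigma(w),\ \gamma_e\in\Sigma(w)\}.
\end{align*}

\begin{lemma}\label{lem chambers}\
\begin{enumerate}
\item If $w\in W_1$, then $\gamma(\lambda_0)>1$ for all $\gamma\in\Sigma(w)\setminus\{\alpha\}$.
\item If $w\in W_2$, then $(\lambda_0,\mu)<0$ for all non-zero $\mu\in\overline{C_w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in W_1$. On $C_w$ we have $\alpha<0$ and $\gamma_e>0$. Hence $\gamma_j=\gamma_e+(j-e)\alpha>0$ on $C_w$ for all $j\leq e$. So $\Sigma(w)$ contains only multiples of $\alpha$, forms $\gamma_j$ with $j>e$, and possibly $\theta$. Part (1) now follows from \eqref{eq values}.

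The root $\theta$ is orthogonal to the roots of $E_7$. Therefore $\alpha$ and $\theta$ are orthogonal as linear forms on $\fa_M^*$, and
\[
(\lambda,\mu)=b_1\alpha(\lambda)\alpha(\mu)+b_2\theta(\lambda)\theta(\mu)
\]
with constants $b_1,b_2>0$. If $w\in W_2$, then $\alpha\leq0$ and $\theta=2\gamma_e+(m-3)\alpha\leq0$ on $\overline{C_w}$. The two forms vanish simultaneously only at the origin. Both are positive at $\lambda_0$, and Part (2) follows.
\end{proof}

Two elements of $W_2$ will be needed. Let $C_{w_*}$ and $C_{w_\circ}$ be the chambers containing the points where $(\alpha,\beta)$ equals $(-1,e-\frac32)$ and $(-1,e-\frac12)$, respectively. Then
\begin{equation}\label{eq wstar}
\Sigma(w_*)=\Sigma\setminus\{\gamma_j\mid j<e-1\},\qquad\Sigma(w_\circ)=\Sigma(w_*)\setminus\{\gamma_{e-1}\}.
\end{equation}
The two chambers are adjacent, and their common wall is $\gamma_{e-1}=0$.

\section{Intertwining operators}\label{sec operators}

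\subsection{Local operators}

Define $c_v(w,\lambda)$ at every place by \eqref{eq cv}, using the local factors of \S\ref{sec sigma}. Put
\[
N_v(w,\lambda):=c_v(w,\lambda)^{-1}A_v(w,\lambda).
\]
We omit the usual $\varepsilon$-factors, since they have no zeros or poles.

We first treat the principal series. For a character $\xi$ of $T(k_v)$ and $\delta\in R$, let $\xi_\delta$ be the character $\xi\circ\delta$ of $k_v^\times$, and write $|\xi_\delta|=\lvert\cdot\rvert_v^{x_\delta(\xi)}$. For $w\in W$, let $A(w,\xi)$ be the standard intertwining operator on the principal series, and put
\[
N(w,\xi):=A(w,\xi)\prod_{\delta>0,\ w\delta<0}\frac{L(1,\xi_\delta)}{L(0,\xi_\delta)}.
\]
The following lemma is a case of a result of Zhang (\cite{Zha97}). We recall the argument.

\begin{lemma}\label{lem principal}
If $x_\delta(\xi)>-1$ for all $\delta>0$ with $w\delta<0$, then $N(w,\cdot)$ is holomorphic and non-zero at $\xi$.
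\end{lemma}

\begin{proof}
We use two standard facts. First,
\[
N(w'w,\xi)=N(w',w\xi)N(w,\xi)\qquad(w,w'\in W),
\]
up to a holomorphic scalar without zeros (\cite[Theorem 7.9]{Sha90}). Second, for the reflection in a simple root $\delta$, the operator is holomorphic where $x_\delta>-1$. Holomorphy of $N(w,\cdot)$ at $\xi$ follows from a reduced decomposition of $w$.

Write $\xi=y\xi'$ with $y\in W$ and $x_\delta(\xi')\geq0$ for all $\delta>0$. Write the longest element as $w_\ell=w'w''$, where $w''$ is the longest element of the subgroup generated by the simple reflections with $x_\delta(\xi')=0$. Then $N(w'',\xi')$ is invertible. The operator $N(w',w''\xi')$ is a non-zero multiple of an absolutely convergent standard intertwining operator, so it is non-zero. Thus $N(w_\ell,\xi')\neq0$.

The operator $N(wy,\xi')$ is a right factor of $N(w_\ell,\xi')$, and all factors in a reduced decomposition of $N(w_\ell,\cdot)$ are holomorphic at $\xi'$. Hence $N(wy,\xi')\neq0$. Since $N(wy,\xi')$ is a multiple of $N(w,\xi)N(y,\xi')$, we conclude that $N(w,\xi)\neq0$.
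\end{proof}

\begin{prop}\label{prop local}
Let $w\in W_1\cup\{w_*\}$, and let $v$ be any place. Then $N_v(w,\lambda)$ is holomorphic and non-zero at $\lambda_0$.
\end{prop}

\begin{proof}
Suppose first that $\pi_v$ is not tempered, and let $x\leq\frac7{64}$ be as in (S2). Then $I(\sigma_v,\lambda)$ is a principal series of $G(k_v)$, induced from a character $\xi$, and $N_v(w,\lambda)=N(w,\xi)$. Let $\delta$ be a root which restricts to $\gamma\in\Sigma(w)$ and has weight $l$ under $\Phi_0$. At $\lambda_0$ we have $x_\delta(\xi)=\gamma(\lambda_0)+lx$. By \eqref{table5}, \eqref{table6}, \eqref{eq values} and \eqref{eq wstar}, this number is at least
\[
-\tfrac12-3x\ \text{ if }\gamma=\gamma_{e-1},\qquad\tfrac12-6x\ \text{ if }\gamma=\gamma_e,\qquad1-8x\ \text{ otherwise}.
\]
All three bounds exceed $-1$, so Lemma \ref{lem principal} applies.

Now suppose that $\pi_v$ is tempered. For $w\in W_1\cup\{w_\circ\}$, we have $\gamma(\lambda_0)>0$ for all $\gamma\in\Sigma(w)$. Since $\sigma_v$ is tempered, $A_v(w,\lambda)$ converges absolutely near $\lambda_0$ (\cite[IV.2]{Wal03}, \cite[Chapter IV]{BW00}). It is non-zero at $\lambda_0$, as one sees from sections supported in the open Bruhat cell. The factors in $c_v(w,\lambda)$ are local $L$-factors of tempered parameters at points of positive real part, so they are holomorphic and non-zero. This proves the assertion for such $w$.

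It remains to pass from $w_\circ$ to $w_*$. The operator $N_v(w_*,\lambda)$ is $N_v(w_\circ,\lambda)$ followed by the normalized rank one operator attached to $\gamma_{e-1}$. In both cases, the Levi subgroup generated by $M$ and $\gamma_{e-1}$ has derived group $\SL_5\times\SL_4$. The rank one operator is induced from the intertwining operator of $\tau_1\lvert\det\rvert^z\times\tau_2$, where $z=\gamma_{e-1}(\lambda)$. Here $\tau_1\otimes\tau_2$ is a tempered representation of $\GL_3\times\GL_2$ if $m=5$, and of $\GL_3\times\GL_1$ if $m=6$. Moreover,
\[
L(z,\sigma_v,r_{\gamma_{e-1}})=L(z,\tau_1\times\tau_2^\vee).
\]
By \cite[Chapter I]{MW89}, this normalized operator is holomorphic for $\re z>-1$. So is the operator in the opposite direction at $-z$ when $\re z<1$, and their product is a scalar without zeros. Hence the operator is invertible for $|\re z|<1$. At $\lambda_0$ we have $z=u_0-1\in[-\frac12,0)$, which completes the proof.
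\end{proof}

\subsection{Residues of the global operators}

For $f=\otimes_vf_v$, it follows from (E4) that
\begin{equation}\label{eq factor}
M(w,\lambda)f=c(w,\lambda)\bigotimes_vN_v(w,\lambda)f_v,\qquad
c(w,\lambda):=\prod_{\gamma\in\Sigma(w)}\frac{\Lambda(\gamma(\lambda),r_\gamma)}{\Lambda(1+\gamma(\lambda),r_\gamma)}.
\end{equation}
If $\sigma_v$ is unramified and $f_v$ is the normalized spherical vector, then $N_v(w,\lambda)f_v$ is the normalized spherical vector.

\begin{prop}\label{prop global}
Each $M(w,\lambda)$ has at most a simple pole along the line $\alpha(\lambda)=1$. Hence
\[
\CM(w,u):=\big[(\alpha(\lambda)-1)M(w,\lambda)\big]_{\lambda=\lambda(u)}
\]
is a meromorphic function of $u$. It has the following properties.
\begin{enumerate}
\item If $w\in W_0$, then $\CM(w,u)=0$.
\item If $w\in W_1$, then $\CM(w,u)$ is holomorphic at $u_0$.
\item Suppose that $\Lambda(s,\pi,\Sym^m\otimes\chi)$ has a pole at $s=u_0$. Let $v_1$ be a finite place where $\pi$ and $\chi$ are unramified. Then there is a section $f$, spherical at $v_1$, such that $\CM(w_*,u)f$ has a pole at $u_0$.
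\end{enumerate}
\end{prop}

\begin{proof}
Let $w\in W_1$. By Lemmas \ref{lem L} and \ref{lem chambers}(1), the function $(\alpha(\lambda)-1)c(w,\lambda)$ is holomorphic at $\lambda_0$. By \eqref{eq factor} and Proposition \ref{prop local}, so is $(\alpha(\lambda)-1)M(w,\lambda)$. This gives Part (2).

In particular, the rank one operator attached to $\alpha$ has at most a simple pole along $\alpha(\lambda)=1$. All other rank one operators are regular at a generic point of that line. The first assertion and Part (1) therefore follow from (E1).

For Part (3), we compute $c(w_*,\lambda)$ on the line. By \eqref{eq values}, the factors indexed by $\gamma_{e-1}$ and $\gamma_e$ contribute
\[
\frac{\Lambda(u-1,r_{\gamma_{e-1}})}{\Lambda(u,r_{\gamma_{e-1}})}\cdot\frac{\Lambda(u,r_{\gamma_e})}{\Lambda(u+1,r_{\gamma_e})}
=\frac{\Lambda(u-1,r_{\gamma_{e-1}})}{\Lambda(u+1,r_{\gamma_e})}\cdot\Lambda(u,\pi,\Sym^m\otimes\chi).
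\]
The quotient on the right is holomorphic and non-zero at $u_0$, by Lemma \ref{lem L}(1) and (3). The factor indexed by $\alpha$ has a simple pole along the line, with a non-zero constant residue. Every other $\gamma\in\Sigma(w_*)$ satisfies $\gamma(\lambda_0)>1$. Hence
\[
\big[(\alpha(\lambda)-1)c(w_*,\lambda)\big]_{\lambda=\lambda(u)}=\kappa(u)\,\Lambda(u,\pi,\Sym^m\otimes\chi),
\]
where $\kappa$ is holomorphic and non-zero at $u_0$. By Proposition \ref{prop local}, we may choose each $f_v$ with $N_v(w_*,\lambda_0)f_v\neq0$. We take the normalized spherical vector at every finite place where $\pi$ and $\chi$ are unramified. Then $\CM(w_*,u)f$ has a pole at $u_0$ by \eqref{eq factor}.
\end{proof}

\section{Proof of the main theorem}\label{sec proof}

Let $v$ be a finite place where $\pi$ and $\chi$ are unramified. The Satake parameter of $I(\sigma_v,\lambda_0)$ is
\begin{equation}\label{eq satake}
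g_v:=\Phi(c(\pi_v),\chi_v(\varpi_v))\,q_v^{-\lambda_0}.
\end{equation}
The next two propositions are Steps (i) and (ii) of the introduction.

\subsection{A pole gives a square-integrable form}

\begin{prop}\label{prop L2}
Suppose that $\Lambda(s,\pi,\Sym^m\otimes\chi)$ has a pole at $s=u_0$. Then $J(g_v)$ is unitary for every finite place $v$ where $\pi$ and $\chi$ are unramified.
\end{prop}

\begin{proof}
Fix such a place $v$, and choose $f$ as in Proposition \ref{prop global}(3) with $v_1=v$. By (E1), (E2) and Proposition \ref{prop global}, the Eisenstein series $E(f,\lambda)$ has at most a simple pole along $\alpha(\lambda)=1$. Its residue
\[
\CE(u):=\big[(\alpha(\lambda)-1)E(f,\lambda)\big]_{\lambda=\lambda(u)}
\]
is a meromorphic family of automorphic forms. The cuspidal components of its constant terms are the sums of the $\CM(w,u)f$ with a given $wMw^{-1}$.

Let $n$ be the largest order of a pole at $u_0$ among the functions $\CM(w,u)f$, $w\in W(M)$. Then $n\geq1$ by the choice of $f$. By (E2), the limit
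\[
\varphi:=\lim_{u\to u_0}(u-u_0)^n\CE(u)
\]
exists and is an automorphic form on $G(k)\backslash G(\A)$. The cuspidal components of its constant terms are the corresponding sums of
\[
\varphi_w:=\lim_{u\to u_0}(u-u_0)^n\CM(w,u)f,
\]
and $\varphi_w$ has exponent $w\lambda_0$.

We claim that $\varphi\neq0$. Some $\varphi_w$ is non-zero by the definition of $n$. Suppose that $w,w'\in W(M)$ carry $M$ to the same Levi subgroup and that $w\lambda_0=w'\lambda_0$. Then $w^{-1}w'$ normalizes $M$ and fixes $\lambda_0$. Since $\lambda_0$ lies on no wall, $w^{-1}w'$ preserves a chamber, and so $w=w'$. The summands of each constant term therefore have distinct real exponents and cannot cancel. This proves the claim.

Since $n\geq1$, Proposition \ref{prop global}(1) and (2) give $\varphi_w=0$ for $w\in W_0\cup W_1$. Thus every cuspidal exponent of $\varphi$ is of the form $w\lambda_0$ with $w\in W_2$. By Lemma \ref{lem chambers}(2) and (E3), $\varphi$ is square-integrable.

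Finally, $\CE(u)$ is spherical at $v$. It is an eigenfunction of the spherical Hecke algebra of $G(k_v)$, with the eigenvalues of $I(\sigma_v,\lambda(u))$. These are holomorphic in $u$, so $\varphi$ is an eigenfunction with Satake parameter $g_v$. The function $x\mapsto\langle\varphi(\cdot\,x),\varphi\rangle/\langle\varphi,\varphi\rangle$ on $G(k_v)$ is therefore the spherical function of $J(g_v)$, and it is positive definite. Hence $J(g_v)$ is unitary.
\end{proof}

\subsection{Non-unitarity}

\begin{prop}\label{prop not unitary}
Let $v$ be a place as in Lemma \ref{lem place} at which $\chi$ is unramified. Then $J(g_v)$ is not unitary.
\end{prop}

\begin{proof}
Put $q=q_v$, and write $c(\pi_v)=a\diag(y,y^{-1})$ with $|a|=|y|=1$. Then $z_v=y^2$, so
\begin{equation}\label{eq generic}
y^{2j}\neq1\qquad(1\leq j\leq4).
\end{equation}
Put $\xi:=a^m\chi_v(\varpi_v)$. By \eqref{eq satake}, $g_v=cq^{-\lambda_0}$ with $c$ compact. If $\delta\in R$ has level $i$ and weight $l$ under $\Phi_0$, then
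\[
\delta(c)=\xi^iy^l,\qquad\delta(g_v)=\xi^iy^lq^{-\delta(\lambda_0)}.
\]

Suppose that $J(g_v)$ is unitary. We first show that $\xi^2=1$. The representation is Hermitian, so $\overline{g_v}^{\,-1}$ is $W$-conjugate to $g_v$. As $R=-R$, the multi-set $\{\delta(g_v)\}_{\delta\in R}$ is stable under complex conjugation. The roots of level zero contribute a stable multi-set on their own, since the weights of $\Phi_0$ are symmetric in each eigenspace of $Z(\wh M)$. So the values at the roots of non-zero level also form a stable multi-set.

By \eqref{eq values}, the numbers $\delta(\lambda_0)$ are as follows:
\begin{itemize}
\item $2u_0+m-3\geq3$ at level two;
\item $u_0+j-e$, with $0\leq j\leq d$, at level one;
\item at most $\frac32$ at the negative levels.
\end{itemize}
Note that $u_0\notin\Z$ and $d-e=4$. Hence, among the roots of non-zero level, the value $2u_0+m-3$ is taken only at $\theta$, and the value $u_0+4$ only at the roots above $\gamma_d$.

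The first of these facts shows that $\theta(c)=\xi^2$ is real. Let $Y$ be the set of eigenvalues of $\diag(y,y^{-1})$ on $r_{\gamma_d}\circ\Phi_0$. It is $\{y^{\pm1},y^{\pm3}\}$ for $m=5$, and $\{1,y^{\pm2}\}$ for $m=6$. The second fact shows that $\xi Y=\xi^{-1}Y$. If $\xi^2=-1$, then $-y\in Y$ in the first case and $-1\in Y$ in the second. Either statement implies $y^2=-1$ or $y^4=-1$, contrary to \eqref{eq generic}. Thus $\xi^2=1$.

We now check the conditions of Proposition \ref{prop criterion} for $\nu=\lambda_0$. Conditions (a) and (c) have just been shown. A root of level one and weight $l$ lies in $R_c$ if and only if $y^l=\xi$. The weights at level one satisfy $|l|\leq m$ and $l\equiv m\pmod2$. Since $\xi=\pm1$, the set of these weights with $y^l=\xi$ is symmetric under $l\mapsto-l$. By \eqref{eq generic}, two distinct members of this set differ by at least $10$. So the set is empty, or $\{0\}$ with $m=6$, or $\{\pm m\}$.

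By \eqref{table5} and \eqref{table6}, the weight $0$ occurs $12$ times at level one for $m=6$. The weights $\pm m$ together occur $6$ times for $m=5$ and $8$ times for $m=6$. Hence $R_c$ contains at most $12$ roots of level one, which is Condition (b). Proposition \ref{prop criterion} now contradicts the unitarity of $J(g_v)$.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem \ref{thm main}}{Proof of the theorem}}

By Lemma \ref{lem sym}, the function $\Lambda(s,\pi,\Sym^m\otimes\chi)$ is meromorphic, satisfies the functional equation, and is holomorphic for $\re s\geq1$. Suppose that it has a pole at $s_0$. Replacing $(\pi,\chi)$ by $(\pi^\vee,\chi^{-1})$ if necessary, we may assume that $\frac12\leq\re s_0<1$. Twisting $\chi$ by an imaginary power of the norm, we may also assume that $s_0=u_0$ is real.

By Lemma \ref{lem place}, there is a place $v$ to which Proposition \ref{prop not unitary} applies, so $J(g_v)$ is not unitary. This contradicts Proposition \ref{prop L2}. Hence the $L$-function is entire.

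By \eqref{eq quotient} and (S3), it is a quotient of two entire functions of order one. Being entire, it has order at most one. It is bounded on the line $\re s=\sigma$ for every large $\sigma$, and by the functional equation also on $\re s=1-\sigma$. The Phragm\'en--Lindel\"of principle shows that it is bounded in vertical strips. \qed

\section{Applications}\label{sec applications}

\subsection{\texorpdfstring{Proof of Corollary \ref{cor twists}}{Twists of higher degree}}

Let $\pi_K$ be the base change of $\pi$ to $K$ (\cite{Lan80,AC89}). By the inductivity of local $L$-factors, the product in the corollary equals $\Lambda(s,\pi_K,\Sym^m\otimes\eta)$. So it suffices to show that $\pi_K$ satisfies the hypothesis of Theorem \ref{thm main}. By \cite{KS02b}, that hypothesis is equivalent to the cuspidality of the symmetric fourth power. We may assume that $K/k$ is cyclic of prime degree $\ell$.

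By \cite{AC89}, a cuspidal representation of $\GL_n$ stays cuspidal under this base change unless $\ell$ divides $n$, and otherwise it can only split into $\ell$ summands of equal rank. Thus $\Sym^4\pi_K$ is cuspidal, or $\ell=5$ and it is an isobaric sum of five characters. If $\ell=5$, then $\pi_K$ and $\Sym^3\pi_K$ are cuspidal. By \cite[Theorem B]{Kim03}, $\Sym^4\pi_K$ is then cuspidal or induced from cuspidal representations of $\GL_2$ and $\GL_3$. Hence it is cuspidal.

Finally, every irreducible representation of a finite nilpotent group is induced from a character of a subgroup, and every subgroup of such a group is subnormal. This gives the last assertion. \qed

\subsection{\texorpdfstring{Proof of Corollary \ref{cor sums}}{Sums of Hecke eigenvalues}}

Let $\pi$ be the representation generated by the form. It is unramified at every prime, and $\Q$ has no non-trivial extension that is unramified at every prime. So $\pi$ is not of dihedral, tetrahedral or octahedral type. Let $y_p^{\pm1}$ be its Satake parameters at $p$, with $|y_p|\geq1$. Summing two geometric series gives
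\[
\sum_{j\geq0}a(p^{mj})T^j=\frac{1+a(p^{m-2})T}{(1-y_p^mT)(1-y_p^{-m}T)}.
\]
Let $L(s,\pi,\Sym^m)$ be the finite part of the $L$-function. For large $\re s$ we obtain
\[
\sum_{n\geq1}\frac{a(n^m)}{n^s}=L(s,\pi,\Sym^m)\prod_pH_p(p^{-s}),
\]
where
\[
H_p(T):=(1+a(p^{m-2})T)\prod_{i=0}^{m-2}(1-y_p^{m-2-2i}T).
\]
The polynomial $H_p$ has constant term $1$ and no linear term, and its coefficient of $T^j$ is $O(|y_p|^{4j})$. Since $|y_p|^4\leq p^{7/16}$ by (S2), for $\re s>\frac12$ we have
\[
H_p(p^{-s})=1+O\big(|y_p|^8p^{-2\re s}\big).
\]
Moreover $|y_p|^8\ll1+|a(p^4)|^2$, and $\sum_p|a(p^4)|^2p^{-\sigma}$ converges for $\sigma>1$ by Rankin--Selberg theory for $\Sym^4\pi$. Hence $\prod_pH_p(p^{-s})$ is holomorphic and bounded in $\re s\geq\frac12+\epsilon$.

By Theorem \ref{thm main}, the function $L(s,\pi,\Sym^m)$ is entire of finite order. By the functional equation and the Phragm\'en--Lindel\"of principle, it grows at most polynomially in vertical strips. The Mellin transform of $h$ decays rapidly in such strips. The corollary follows from Mellin inversion, after moving the contour to $\re s=\frac12+\epsilon$. \qed

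\begin{thebibliography}{HJLLZ25}

\bibitem[AC89]{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton Univ. Press, 1989.

\bibitem[AM25]{AM25} H. Atobe and A. M\'inguez, \emph{Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[Bar10]{Bar10} D. Barbasch, \emph{The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu 9 (2010), 265--356.

\bibitem[BM89]{BM89} D. Barbasch and A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989), 19--37.

\bibitem[BM93]{BM93} D. Barbasch and A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993), 611--635.

\bibitem[BM96]{BM96} D. Barbasch and A. Moy, \emph{Unitary spherical spectrum for $p$-adic classical groups}, Acta Appl. Math. 44 (1996), 3--37.

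\bibitem[BB11]{BB11} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011), 581--605.

\bibitem[BW00]{BW00} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 471--542.

\bibitem[GS01]{GS01} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001), 79--107.

\bibitem[HT01]{HT01} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, Princeton Univ. Press, 2001.

\bibitem[HJLLZ25]{HJLLZ25} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo and Q. Zhang, \emph{On the complementary Arthur representations and unitary dual for $p$-adic classical groups}, arXiv:2505.11381.

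\bibitem[Hen00]{Hen00} G. Henniart, \emph{Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique}, Invent. Math. 139 (2000), 439--455.

\bibitem[Hen09]{Hen09} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009), 33--45.

\bibitem[JPSS83]{JPSS83} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983), 367--464.

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981), 499--558, 777--815.

\bibitem[JZ87]{JZ87} H. Jacquet and D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. Amer. Math. Soc. 300 (1987), 1--48.

\bibitem[Kim99]{Kim99} H. Kim, \emph{Langlands--Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions}, Canad. J. Math. 51 (1999), 835--849.

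\bibitem[Kim03]{Kim03} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003), 139--183.

\bibitem[KS99]{KS99} H. Kim and F. Shahidi, \emph{Symmetric cube $L$-functions for $\GL_2$ are entire}, Ann. of Math. 150 (1999), 645--662.

\bibitem[KS02a]{KS02a} H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, with an appendix by C. Bushnell and G. Henniart, Ann. of Math. 155 (2002), 837--893.

\bibitem[KS02b]{KS02b} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002), 177--197.

\bibitem[Lan70]{Lan70} R. Langlands, \emph{Problems in the theory of automorphic forms}, Lecture Notes in Math. 170, Springer, 1970, 18--61.

\bibitem[Lan71]{Lan71} R. Langlands, \emph{Euler products}, Yale Univ. Press, 1971.

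\bibitem[Lan80]{Lan80} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud. 96, Princeton Univ. Press, 1980.

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge Univ. Press, 1995.

\bibitem[MT11]{MT11} G. Mui\'c and M. Tadi\'c, \emph{Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations}, in: On certain $L$-functions, Clay Math. Proc. 13, 2011, 375--438.

\bibitem[NT22]{NT22} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.

\bibitem[Sha81]{Sha81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981), 297--355.

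\bibitem[Sha90]{Sha90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990), 273--330.

\bibitem[Shi75]{Shi75} G. Shimura, \emph{On the holomorphy of certain Dirichlet series}, Proc. London Math. Soc. 31 (1975), 79--98.

\bibitem[Tad86]{Tad86} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 335--382.

\bibitem[Wal03]{Wal03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003), 235--333.

\bibitem[Yan21]{Yan21} L. Yang, \emph{Holomorphy of adjoint $L$-functions for $\GL(n)$: $n\leq4$}, Math. Ann. 381 (2021), 1745--1805.

\bibitem[Zha97]{Zha97} Y. Zhang, \emph{The holomorphy and nonvanishing of normalized local intertwining operators}, Pacific J. Math. 180 (1997), 385--398.

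\end{thebibliography}

\end{document}
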